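# Wiener's criterion for quasilinear parabolic equations with measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge1$, $p>2n/(n+1)$ and $p\ne2$. We prove a Wiener criterion, in arbitrary bounded space–time open sets, for all strictly monotone equations $u_t=\operatorname{div}\mathcal A(x,t,\nabla u)$ of $p$-growth with measurable coefficients. The criterion does not involve $\mathcal A$, so all these equations have the same regular boundary points. This is false for $p=2$. For $p<2$ a single series decides regularity. The range of $p$ is optimal for the criterion. For the $p$-Laplacian we also prove a sharp Petrovskiĭ test for all $p\ne 2$, including the subcritical range, and show that one barrier is insufficient for every $p>2$ in every dimension.

## 1. Introduction

Let $\Theta\subset\mathbb R^{n+1}$ be bounded and open, with the origin $0\in\partial\Theta$, and put $E=\mathbb R^{n+1}\setminus\Theta$. Throughout, $1<p<\infty$, $p\neq2$, $p'=p/(p-1)$ and $p_c=2n/(n+1)$. We study
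$$\partial_tu=\operatorname{div}\mathcal A(x,t,\nabla u),\tag{1.1}$$
where $\mathcal A(z,\xi)$ is measurable in $z=(x,t)\in\mathbb R^{n+1}$, continuous in $\xi$, and
$$\mathcal A(z,\xi)\cdot\xi\ge\Lambda^{-1}|\xi|^p,\quad|\mathcal A(z,\xi)|\le\Lambda|\xi|^{p-1},\quad(\mathcal A(z,\xi)-\mathcal A(z,\xi'))\cdot(\xi-\xi')>0\ \ (\xi\ne\xi').\tag{1.2}$$
The model case is $u_t=\Delta_pu$.

We use the Perron method as in [6, 12]. A function is *superparabolic* if it is lower semicontinuous, finite on a dense set, and obeys the comparison principle with continuous solutions on space–time boxes. For $f\in C(\partial\Theta)$, $\overline Hf$ is the infimum of the superparabolic functions that are bounded below and have lower limit at least $f$ on all of $\partial\Theta$. The lower solution $\underline Hf$ is defined symmetrically. Put
$$J_{\mathcal A}=\sup_{f\in C(\partial\Theta)}\ \limsup_{\Theta\ni z\to0}|\overline Hf(z)-f(0)|\in[0,\infty].$$
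The origin is *regular* if $J_{\mathcal A}=0$.

### Previous results

The following results concern $\Delta_p$.

- Björn, Björn, Gianazza and Parviainen [6] characterised regularity by a family of barriers. They also showed that multiplying $\Delta_p$ by a positive constant does not change the regular points.
- Avelin and Parviainen [1] proved Wiener criteria in arbitrary bounded open sets for $n\ge2$ and $p>p_c$. These require a series to diverge at every obstacle height. To my knowledge they are the best characterisations known.
- One barrier does not imply regularity if $1<p<2$ (Björn, Björn and Gianazza [5]) or $2<p<n$ (Avelin and Parviainen [2]).
- The domains $|x|<K(-t)^q$ were classified in [5], except for $p<2$, $q=1/p$. That case was settled in [1] for $n\ge2$, $p>p_c$.

For measurable coefficients, Wiener-type results are known in cylinders; see [11, 18] and the references in [1].

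### New results

For compact $K\subset\mathbb R^{n+1}$ and $\lambda>0$ let
$$\operatorname{cap}_\lambda(K)=\inf\iint\Big(\lambda^{p-1}|\nabla\varphi|^p+\lambda^{p'-1}|F|^{p'}+\lambda|\partial_t\varphi-\operatorname{div}F|\Big)\,dx\,dt.$$
The infimum is over $\varphi\in C_c^\infty(\mathbb R^{n+1})$ with $\varphi\ge\mathbf 1_K$ and $F\in C_c^\infty(\mathbb R^{n+1};\mathbb R^n)$. This is a variant of the capacities in [10, 17].

Write $B_r=\{x\in\mathbb R^n:|x|<r\}$ and, for $j\ge1$,
$$\tau_j=2^{-j},\qquad I_j=[-2\tau_j,-\tau_j],\qquad r_j(\delta)=(\delta^{p-2}\tau_j)^{1/p}.$$
Call $\delta>0$ *$(j,\lambda)$-admissible* if
$$\operatorname{cap}_\lambda\big(E\cap(\overline B_r\times I_j)\big)\ge\delta r^n,\qquad r=r_j(\delta).$$
With $\sup\emptyset=0$, let $\delta_j(\lambda)$ be the supremum of these $\delta$, and let
$$\lambda_*=\sup\Big\{\lambda>0:\sum_j\delta_j(\lambda)<\infty\Big\}.$$

**Theorem A.** *Let $n\ge1$, $p>p_c$, $p\ne2$, and let $\mathcal A$ satisfy (1.2). Then*
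$$C^{-1}\lambda_*\le J_{\mathcal A}\le C\lambda_*,\qquad C=C(n,p,\Lambda).$$
*Moreover:*

1. *The origin is regular if and only if $\sum_j\delta_j(\lambda)=\infty$ for every $\lambda>0$.*
2. *Equation (1.1) has exactly the same regular points as $u_t=\Delta_pu$.*
3. *If $p<2$, the origin is regular if and only if $\sum_j\delta_j(1)=\infty$. Otherwise $J_{\mathcal A}=\infty$.*

Compared with [1], this covers measurable coefficients and $n=1$, and it needs only one series when $p<2$. Statement 2 is a parabolic Littman–Stampacchia–Weinberger theorem. For $p=2$ it fails even for $u_t=a\Delta u$ with constant $a$, by Petrovskiĭ's criterion.

Statement 3 also sharpens the barrier theorem of [6]. For $p_c<p<2$ the barriers $w_i$ need not tend to zero at the origin: it suffices that $\sup_i\limsup_{z\to0}w_i<\infty$. Indeed, given $f$ and $\varepsilon>0$, some $i$ satisfies $|\overline Hf-f(0)|\le\varepsilon+w_i$. Thus $J$ is finite, and hence zero.

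The next theorem includes the subcritical range. Let $E_t=\{x:(x,t)\in E\}$ and $\zeta_j=\min\{|x|:x\in E_t,\ t\in I_j\}$.

**Theorem B.** *Consider $u_t=\Delta_pu$ with $n\ge1$. Suppose that, for some $\alpha>0$,*
$$|E_t\cap(x+B_r)|\ge\alpha|B_r|\qquad(-1\le t<0,\ x\in E_t,\ 0<r\le1).$$
*(This holds if the time slices of $\Theta$ are convex.) If $1<p<2$, the origin is regular if and only if*
$$\sum_j\min\{1,(2^j\zeta_j^p)^{-1/(2-p)}\}=\infty.$$
*If $p>2$, it is regular if and only if $\liminf_j2^j\zeta_j^p=0$.*

Thus, for all $1<p<2$ and $n\geq1$, the tip of $|x|<K(-t)^{1/p}|\log(-t)|^s$ is regular exactly when $s\le(2-p)/p$. The case $s=0$ completes the classification in [5].

**Theorem C.** *For every $p>2$ and $n\ge1$ there is an irregular boundary point for $u_t=\Delta_pu$ that admits a barrier: a positive superparabolic function that tends to zero at the point and has positive lower limit at every other boundary point.*

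Section 7 shows that the criterion of Theorem A fails for every $p\le p_c$. I do not obtain a criterion for arbitrary domains in that range.

**Credit for the methods.** The form of the Wiener terms and the chain of nested cylinders in Section 4 are as in [1]. The level iteration in Section 5 goes back to Kilpeläinen and Malý [13], and a version of it is used in [1] for $p<2$. Here one estimate, Lemma 5.2, treats both ranges using only (1.2). For $p>2$ it uses a growth norm of the kind in [3, 9]. The truncation estimates follow Boccardo and Gallouët [4].

## 2. Preliminaries

"Solution" and "supersolution" mean *continuous* weak solution and supersolution, with $\nabla u\in L^p_{\rm loc}$. We abbreviate $\mathcal A=\mathcal A(x,t,\nabla u)$. A supersolution has the Riesz measure $\mu_u=\partial_tu-\operatorname{div}\mathcal A\ge0$. By continuity of $u$, it does not charge time slices. Constants depend only on $n,p,\Lambda$ unless stated otherwise.

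The class (1.2) is preserved by translations, by $u\mapsto-u$, and by the scaling
$$\tilde u(x,t)=\delta^{-1}u(rx,\delta^{2-p}r^pt).\tag{2.1}$$
If $\tilde K$ corresponds to $K$ under (2.1), a change of variables gives
$$\mu_{\tilde u}(\tilde K)=\frac{\mu_u(K)}{\delta r^n},\qquad\operatorname{cap}_{\lambda/\delta}(\tilde K)=\frac{\operatorname{cap}_\lambda(K)}{\delta r^n}.$$

### Quoted facts

These facts hold under (1.2) when $p>2n/(n+2)$, and for $\Delta_p$ when $p>1$ (see [6, §2]).

**(F1) Comparison** ([15, Lemma 3.5, Theorem 4.8], [6, Theorem 2.4]). Supersolutions are superparabolic. Let $u$ be superparabolic and $v$ subparabolic in a bounded open set. If $\infty\ne\limsup v\le\liminf u\neq-\infty$ at all boundary points with $t<T$, then $v\le u$ for $t<T$. In particular $\underline Hf\le\overline Hf$.

**(F2) Existence** ([14, 15]). Let $Q=B_R\times(t_1,t_2)$. The Dirichlet problem with continuous data on the parabolic boundary $\partial_pQ$ has a solution in $C(\overline Q)$. For $0\le\psi\in C_c(Q)$ there is a smallest supersolution $R_\psi\ge\psi$. It lies in $C(\overline Q)$, vanishes on $\partial_pQ$, and is a solution in $\{R_\psi>\psi\}$. We call it a *potential*.

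**(F3) Convergence** ([7, Chapters III–IV], [15, Theorem 5.3]). A bounded monotone sequence of solutions converges locally uniformly to a solution.

**(F4) Expansion of positivity** ([8, Chapter 4, Propositions 4.1 and 5.1]). For each $\alpha\in(0,1)$ there are $b>0$ and $\eta_0\in(0,1)$ with the following property. Let $M,\rho>0$ and $s=-bM^{2-p}\rho^p$. Let $u$ be a supersolution near $\overline B_{16n\rho}\times[s,0]$ that is nonnegative on this set. Then
$$|\{u(\cdot,s)\ge M\}\cap B_\rho|\ge\alpha|B_\rho|\quad\Longrightarrow\quad u\ge\eta_0M\ \text{ on }B_\rho\times[\eta_0s,0].$$

### The chain rule

If $u$ is a supersolution and $G'$ is Lipschitz and piecewise $C^1$, then
$$\partial_tG(u)-\operatorname{div}(G'(u)\mathcal A)+G''(u)\,\mathcal A\cdot\nabla u=G'(u)\mu_u.\tag{2.2}$$
For smooth $G$, mollify the equation in space and time, multiply by $G'(u_\varepsilon)$, and let $\varepsilon\to0$. Here $u_\varepsilon\to u$ locally uniformly and $\nabla u_\varepsilon\to\nabla u$ in $L^p_{\rm loc}$. The general case follows by approximation, since $\nabla u=0$ a.e. on level sets. A further limit gives
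$$\partial_t(u-k)_+-\operatorname{div}(\mathbf 1_{\{u>k\}}\mathcal A)\le\mathbf 1_{\{u>k\}}\mu_u.\tag{2.3}$$
With $k=0$ this shows that $R_\psi$ is a solution outside $\operatorname{supp}\psi$. By minimality and comparison, $R_\psi\le\max\psi$, and $R_\psi=0$ before the first time in $\operatorname{supp}\psi$.

### Capacity

Put $\vartheta=\min\{p-1,p'-1\}$; the larger of these two numbers is $1/\vartheta$. The following properties are immediate from the definition.

- **(C1)** $L^{\vartheta}\operatorname{cap}_\lambda\le\operatorname{cap}_{L\lambda}\le L^{1/\vartheta}\operatorname{cap}_\lambda$ for $L\ge1$.
- **(C2)** The capacity is monotone and is continuous along decreasing sequences of compact sets. Also $\operatorname{cap}_\lambda(\bigcup_{i=1}^NK_i)\le N^{1/\vartheta}\sum_i\operatorname{cap}_\lambda(K_i)$.
- **(C3)** $\operatorname{cap}_1(\overline B_\rho\times[-2,-1])\le C(1+\rho)^n$.
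- **(C4)** Every test pair satisfies $\int\varphi(x,t)\,dx\le\|\partial_t\varphi-\operatorname{div}F\|_{L^1}$. Hence $\operatorname{cap}_\lambda(K)\ge\lambda|K_t|$ for each time slice $K_t$.

**Lemma 2.1.** *Let $0\le u\le\lambda$ be a supersolution near $\overline B_{2R}\times[t_1,t_2]$, where $\lambda^{p-2}(t_2-t_1)\le R^p$. Then $\mu_u(K)\le C\operatorname{cap}_\lambda(K)$ for compact $K\subset\overline B_R\times[t_1,t_2]$.*

*Proof.* By scaling, assume $\lambda=R=1$. Let $(\varphi,F)$ be a test pair with energy $e$, and put $g=\partial_t\varphi-\operatorname{div}F$. Take a smooth $S:\mathbb R\to[0,1]$ with $S=0$ on $(-\infty,\frac12]$ and $S=1$ on $[1,\infty)$. Take a cutoff $\eta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. Then $\phi=\eta S(\varphi)$ satisfies $\partial_t\phi=\operatorname{div}F_1+g_1$, where
$$F_1=\eta S'F,\qquad g_1=\eta S'g-\eta S''F\cdot\nabla\varphi-S'F\cdot\nabla\eta.$$
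By (C4), each time slice of $\{\varphi\ge\frac12\}$ has measure at most $2e$. So, integrating over $t_1<t<t_2$,
$$\sup_t\int\phi\,dx+\iint\big(|\nabla\phi|^p+|F_1|^{p'}+|g_1|\big)\le Ce.$$
Test (2.2), for $G(u)=2u-u^2/2$, with $\phi^q$, where $q=\max\{p,p'\}>2$. Substitute the formula for $\partial_t\phi$ and integrate by parts. This gives
$$\mu_u(K)+\Lambda^{-1}\iint\phi^q|\nabla u|^p\le Ce+C\iint\phi^{q-1}\big(|\nabla u|^{p-1}|\nabla\phi|+|F_1||\nabla u|\big).$$
Since $(q-1)p'\ge q$ and $(q-1)p\ge q$, Young's inequality yields $\mu_u(K)\le Ce$. ∎

### Exponents

From here through Section 5 assume $p>p_c$, except in Proposition 4.1. Equivalently,
$$\omega:=1+n(p-2)/p>0.$$
If $r^p=\delta^{p-2}\tau$, then $\delta r^n=\tau^{n/p}\delta^\omega$. By (C3) and scaling, every $(j,\lambda)$-admissible $\delta$ satisfies
$$\min\{\delta,\delta^\omega\}\le C\max\{\lambda^{p-1},\lambda^{p'-1}\}.\tag{2.4}$$

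Since $p-1+p/n>1$, we can fix $0<\beta<\min\{p-1,1/n\}$ so small that
$$\gamma:=(1+\beta)(p-1),\qquad m:=p-1-\beta+p/n$$
satisfy $m>\max\{1,\gamma\}$, and $\gamma<1$ if $p<2$.

**Lemma 2.2.** *Let $B$ be a ball of radius at least $\frac12$, let $|I|\le3$, and let $w\ge0$ satisfy*
$$\sup_{t\in I}\int_Bw+\iint_{B\times I}|\nabla w|^p(1+w)^{-1-\beta}\le X.$$
*Then $\iint_{B\times I}w^m\le C(n,p,X)$.*

*Proof.* Put $s=p/(p-1-\beta)$ and $g=(1+w)^{1/s}-1$. Then
$$g^s\le w,\qquad|\nabla g|^p\le|\nabla w|^p(1+w)^{-1-\beta},\qquad w^m\le w+Cg^{sm}.$$
As $sm=p(1+s/n)$, the Gagliardo–Nirenberg inequality reads
$$\int_Bg^{sm}\le C\int_B|\nabla g|^p\Big(\int_Bg^s\Big)^{p/n}+C|B|^{1-m}\Big(\int_Bg^s\Big)^m.$$
Integrate in time. ∎

## 3. Capacity produces positivity

In this section $K\subset\overline B_1\times[-2,-1]$ is compact and $\operatorname{cap}_\lambda(K)\ge1$. No constant depends on $\lambda$.

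**Lemma 3.1.** *There are $R\ge4$ and $h,\alpha\in(0,1)$ with the following property. Let $Q=B_R\times(-3,0)$, and let $u\geq0$ be a supersolution in $Q$ with $u\ge\lambda$ on $K$. Then*
$$|\{u(\cdot,s)\ge h\}\cap B_R|\ge\alpha|B_R|\qquad(-\tfrac12\le s<0).$$

*Proof.* Until $R$ is fixed, the constants are independent of $R\geq4$.

Let $v\in C(\overline Q)$ be any supersolution vanishing on $\partial_pQ$, and put $M=\mu_v(Q)$. Let $G$ be convex as in (2.2), with $G(0)=G'(0)=0$ and $G'\le1$. Integrate (2.2) for $G((v-\varepsilon)_+)$ and let $\varepsilon\to0$. We obtain
$$\int G(v(x,t))\,dx+\Lambda^{-1}\int_{-3}^t\!\int G''(v)|\nabla v|^p\le M.\tag{3.1}$$
In particular $\int v(x,t)\,dx\le M$.

*Step 1: a minorant of definite mass.* Take a cutoff $\chi\in C_c(B_2\times(-3,-\frac34))$ equal to $1$ on $K$. Let $v$ be the potential of $\chi\min\{u,\lambda\}$ in $Q$. Then $v\le\min\{u,\lambda\}$ and $v=\lambda$ on $K$. By (3.1), $\iint|\nabla v|^p\le\Lambda\lambda M$.

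Take a smooth $S:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Put
$$\varphi=S(v/\lambda)\mathbf 1_{\{t<-1/2\}},\qquad F=\lambda^{-1}S'(v/\lambda)\,\mathcal A(x,t,\nabla v)\mathbf 1_{\{t<-1/2\}}.$$
These have compact support, and $\varphi=1$ near $K$. By (2.2) and the preceding bounds, $\lambda(\partial_t\varphi-\operatorname{div}F)$ is a measure of total variation at most $CM$. Also
$$\iint\big(\lambda^{p-1}|\nabla\varphi|^p+\lambda^{p'-1}|F|^{p'}\big)\le CM.$$
Mollifying gives $1\le\operatorname{cap}_\lambda(K)\le CM$. Thus $M\ge c_1$ for a constant $c_1\in(0,1]$.

Choose $t_*\le-\frac34$ with $\mu_v(\{t\le t_*\})=c_1$. For $t>t_*$ replace $v$ by the solution with initial values $v(\cdot,t_*)$ and zero lateral values. Its gradient is in $L^p$ up to $t_*$, by (2.2). The new $v$ is a supersolution with $v\le u$. Its measure has mass $c_1$ and is carried by $B_2\times(-3,-\frac34]$.

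*Step 2: the mass does not escape.* For $0<\varepsilon\le1$, use (3.1) with $G'(v)=1-(1+v/\varepsilon)^{-\beta}$. This gives
$$\iint|\nabla v|^p(\varepsilon+v)^{-1-\beta}\le C\varepsilon^{-\beta}.$$
With $\varepsilon=1$, Lemma 2.2 yields $\iint v^m\le C$. With $\varepsilon=R^{-n}$, Hölder's inequality yields
$$\iint|\nabla v|^{p-1}\le CR^{n\beta/p'}\Big(\iint_Q(R^{-n}+v)^\gamma\Big)^{1/p}.$$
If $p>2$, then $1<\gamma<m$, so the right side is at most $CR^{n\beta}$. If $p<2$, Jensen's inequality bounds the last integral by $CR^{n(1-\gamma)}$, so the right side is at most $CR^{n(2-p)/p}$. Both bounds are $o(R)$.

Test the equation with a cutoff $\eta\in C_c^\infty(B_R)$ such that $\eta=1$ on $B_2$ and $|\nabla\eta|\le C/R$. Fixing $R$ large, we get
$$\int v(x,s)\,dx\ge c_1/2\qquad(-\tfrac34\le s<0).$$

*Step 3: the mass does not concentrate.* At some time in $(-\frac34,-\frac12)$ we have $\int v^m\le C$. Fix a constant $k$ so large that $\int(v-k)_+\le c_1/8$ at that time. By (2.3) this bound persists at later times. So for $-\frac12\le s<0$,
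$$c_1/2\le h|B_R|+k\,|\{v(\cdot,s)\ge h\}|+c_1/8.$$
Take $h=c_1/(8|B_R|)$. ∎

**Lemma 3.2.** *There are $C_0,L\ge1$ and $c>0$ with the following property. Let $u$ be a supersolution near $\overline B_L\times[-3,0]$, nonnegative on this set, with $u\ge C_0\lambda$ on $K$. Then $u\ge c$ on $\overline B_1\times[-c,0]$.*

*Proof.* Take $R,h,\alpha$ from Lemma 3.1, the corresponding $b$ from (F4), and $L=16nR$.

If $p<2$, take $C_0=1$. Fix $M\le h$ with $bM^{2-p}R^p\le\frac12$, and apply (F4) with $\rho=R$.

Let $p>2$. Fix an integer $N\ge\max\{2,2bh^{2-p}R^p\}$, and divide $[-2,-1]$ into $N$ equal intervals. By (C2), the part $K'$ of $K$ over one of them has $\operatorname{cap}_\lambda(K')\ge N^{-p}$.

Apply (2.1) with $r=1$ and $\delta=N^{1/(p-2)}$, and translate time so that this interval becomes $[-2,-1]$. By (C1),
$$\operatorname{cap}_{C_0\lambda/\delta}(\tilde K')\ge\delta^{-1}C_0^\vartheta N^{-p}\ge1$$
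if $C_0$ is large. Lemma 3.1 then gives, in the original variables, a time $s\in[-2,-\frac12]$ with
$$|\{u(\cdot,s)\ge\delta h\}\cap B_R|\ge\alpha|B_R|.$$
Define $M$ by $bM^{2-p}R^p=|s|$. Then $c\le M\le\delta h$ by the choice of $N$, and (F4) applies. ∎

## 4. The upper bound for the jump

Fix $L\ge1$ and $c\in(0,1)$. Call $q>0$ *$(j,a)$-effective* if the following holds for $r=r_j(q)$ and $Z=\overline B_{Lr}\times[-3\tau_j,0]$:

> Every supersolution $u$ near $Z$ with $u\ge0$ on $Z$ and $u\ge a$ on $E\cap Z$ satisfies $u\ge cq$ on $Z'=\overline B_r\times[-c\tau_j,0]$.

We require this both for $\mathcal A$ and for the reflected operator $-\mathcal A(z,-\xi)$.

**Proposition 4.1.** *Let $p\ne2$ and suppose (F1)–(F3) hold. Let $q_j\ge0$ be bounded with $\sum q_j=\infty$. If every nonzero $q_j$ is $(j,a)$-effective, then $J_{\mathcal A}\le a$.*

*Proof. Selection.* Discard the indices with $q_j<j^{-2}$. The series still diverges, and $r_j:=r_j(q_j)\to0$. Let $Z_j,Z_j'$ be the corresponding cylinders. Fix an integer $N$ with $2^{N/2}\ge L^p$ and $2^N\ge3/c$. Restrict to a residue class modulo $N$ on which the series diverges.

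Say that $i<j$ *conflict* if $Z_j\not\subset Z_i'$. A conflict forces $Lr_j>r_i$, and hence $(q_j/q_i)^{p-2}>2^{(j-i)/2}$. Therefore
$$\min\{q_i,q_j\}\le2^{-|i-j|/(2|p-2|)}\max\{q_i,q_j\}.$$
From a finite set of indices, select one with largest $q_j$, delete those conflicting with it, and repeat with the rest. The terms deleted at each step sum to at most a constant times the selected term. So there are finite conflict-free sets $S$, with $\min S$ arbitrarily large, for which $\sum_Sq_j$ is arbitrarily large.

*Barriers.* Let $f\in C(\partial\Theta)$ with $f(0)=0$. Take $h>a+\max|f|$ and $0<\varepsilon<h$. Choose $\varrho$ so that $|f|\le\varepsilon$ on $\partial\Theta\cap\overline Q$, where $Q=B_{2\varrho}\times(-2\varrho,2\varrho)$.

Put $K=E\cap(\overline B_\varrho\times[-\varrho,0])$. For large $\ell$, let $u_\ell$ be the potential in $Q$ of $h(1-\ell\operatorname{dist}(\cdot,K))_+$ for the reflected operator. Choose $S$ so that $c\sum_Sq_j>h$ and all its cylinders lie in $\overline B_\varrho\times[-\varrho,0]$.

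Let $m_j=\min_{Z_j}u_\ell$. If $m_j\le h-a$, effectiveness applied to $u_\ell-m_j$ gives $u_\ell\ge m_j+cq_j$ on $Z_j'$. This cannot happen for all $j\in S$, since the cylinders are nested and $u_\ell\le h$. Hence $u_\ell\ge h-a$ on the smallest $Z_j$, which does not depend on $\ell$.

Let $r_*$ be the radius of that cylinder. In $B_{r_*}\times(0,\varrho)$, each $u_\ell$ lies above the solution with parabolic boundary values $(h-a)(1-|x|/r_*)$. So the decreasing limit $u=\lim u_\ell$ satisfies
$$\liminf_{z\to0}u(z)\ge h-a.$$
It tends to zero on $\partial_pQ$, and by (F3) it solves the reflected equation in $\Theta\cap Q$.

Define
$$W=\min\{h,\ \varepsilon+h-u+ht_+/\varrho\}\ \text{ in }\Theta\cap Q,\qquad W=h\ \text{ in }\Theta\setminus Q.$$
Since $W=h$ near $\partial Q$, it is a supersolution of (1.1) in $\Theta$. Its boundary lower limits are at least $f$. Thus $\limsup_{z\to0}\overline Hf\le a+\varepsilon$. Exchanging the two operators gives $\liminf_{z\to0}\underline Hf\ge-a-\varepsilon$. Now use $\underline Hf\le\overline Hf$ and let $\varepsilon\to0$. ∎

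**Proof that $J_{\mathcal A}\le C_0\lambda_*$.** Let $\lambda>\lambda_*$. By Lemma 3.2 and scaling, every $(j,\lambda)$-admissible number is $(j,C_0\lambda)$-effective. Choose admissible $q_j\ge\delta_j(\lambda)/2$, with $q_j=0$ if there is none. The $q_j$ are bounded by (2.4), and their sum diverges. Proposition 4.1 gives $J_{\mathcal A}\le C_0\lambda$. ∎

## 5. The lower bound for the jump

An *excess* is a function $w=(u-l)_+$, where $u$ is a potential and $l>0$, extended by zero to all $x\in\mathbb R^n$. We write $\mu=\mu_u$ and consider only times in the interior of the time interval of $u$.

An excess vanishes near the lateral boundary. So (2.2), for $G(0)=G'(0)=0$, and (2.3), for $k\geq 0$, hold for $w$ on all of $\mathbb R^n$.

**Lemma 5.1.** *Let $w$ be an excess, $0<T\le1$ and $\nu=\mu(B_1\times(0,T))$. Assume*
$$\int_{B_1}w(x,0)\,dx+\nu\le2.$$
*If $p>2$, assume also $\int_0^T\!\int_{B_1}w^\gamma\le1$. Then, with constants $C,\varepsilon_0>0$ independent of $T$,*
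$$\sup_{0\le t\le T}\int_{B_{3/4}}w+\int_0^T\!\!\int_{B_{3/4}}w^m\le C,\tag{5.1}$$
$$\int_{B_{1/2}}(w(x,T)-k)_+\,dx\le\nu+CT^{-1}k^{-\varepsilon_0}\qquad(k\ge1).\tag{5.2}$$

*Proof.* Take $G'(w)=1-(1+w)^{-\beta}$, so that $w/2-C\le G(w)\le w$. Test (2.2) with $\eta^q$, where $q\geq p$ and $\eta\in C_c^\infty(B_1)$ is a cutoff equal to $1$ on $B_{3/4}$. Young's inequality gives
$$\sup_t\int\eta^qw+\iint\eta^q|\nabla w|^p(1+w)^{-1-\beta}\le C+C\iint\eta^{q-p}(1+w)^\gamma,\tag{5.3}$$
with all spatial integrals over $B_1$.

If $p>2$, take $q=p$; the right side is bounded by hypothesis. If $p<2$, take $q=p/(1-\gamma)$. The last integrand is then $(\eta^q(1+w))^\gamma$, which is absorbed by the first term because $\gamma<1$. In both cases the left side is at most $C$, and Lemma 2.2 gives (5.1).

Next choose $s\in(0,T)$ with $\int_{B_{3/4}}w(x,s)^m\,dx\le C/T$. Test (2.3) on $(s,T)$ with a cutoff between $B_{1/2}$ and $B_{3/4}$:
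$$\int_{B_{1/2}}(w(x,T)-k)_+\,dx\le CT^{-1}k^{1-m}+\nu+C\int_0^T\!\!\int_{B_{3/4}\cap\{w>k\}}|\nabla w|^{p-1}.$$
By Hölder's inequality, (5.3) and (5.1), the last integral is at most
$$C\Big(\int_0^T\!\!\int_{B_{3/4}\cap\{w>k\}}(1+w)^\gamma\Big)^{1/p}\le Ck^{(\gamma-m)/p}.\qquad∎$$

Call a measure $\nu$ on $\mathbb R^n$ *$(\kappa,\tau,d)$-small* if
$$\nu(B_r)\le\kappa\delta r^n\quad\text{whenever }\delta\ge d\text{ and }r^p=\delta^{p-2}\tau.$$
We identify a function $g$ with the measure $g\,dx$.

**Lemma 5.2.** *There are constants $\kappa,\kappa'\in(0,1]$, $k\ge1$ and $\sigma=2^{-N}$, $N\in\mathbb N$, with the following property. Let $w$ be an excess. Suppose $w(\cdot,-\tau)$ is $(\kappa,\tau,d)$-small and $\mu(\,\cdot\times(-\tau,-\sigma\tau))$ is $(\kappa',\tau,d)$-small. Then $(w(\cdot,-\sigma\tau)-kd)_+$ is $(\kappa,\sigma\tau,d/2)$-small.*

*Proof.* By scaling, assume $\tau=d=1$. We must show that
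$$\int_{B_r}(w(x,-\sigma)-k)_+\,dx\le\kappa\delta r^n\qquad(\delta\ge\tfrac12,\ r^p=\sigma\delta^{p-2}).\tag{5.4}$$
The right side is always at least $\kappa\sigma^{n/p}2^{-\omega}$.

*The case $p<2$.* Take $\kappa=1$ and $\sigma=\frac14$. All radii in (5.4) are then at most $\frac12$. So (5.2) proves (5.4) when $k$ is large and $\kappa'$ is small.

*The case $p>2$.* Require $\kappa'\le\kappa$. For $\rho\ge1$ define
$$W_\rho(y,s)=\kappa^{-1}\rho^{-p/(p-2)}\,w(\rho y,-1+\kappa^{2-p}s),\qquad0\le s\le T:=(1-\sigma)\kappa^{p-2}.$$
This is a scaling of the form (2.1). By hypothesis, the initial mass and the source mass of each $W_\rho$ in $B_1$ are at most $1$.

Put
$$Y(s)=\sup_{\rho\ge1}\int_0^s\!\!\int_{B_1}W_\rho^\gamma.$$
Since $w$ is bounded, $Y$ is continuous, and $Y(0)=0$. If $Y(s)\le1$, then (5.1) holds on $[0,s]$ for every $W_\rho$. Using $W_\rho(y,\cdot)=2^{p/(p-2)}W_{2\rho}(y/2,\cdot)$ and Hölder's inequality, we get
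$$Y(s)\le Cs^{1-\gamma/m}\le C\kappa^{(p-2)(1-\gamma/m)}.$$
Fix $\kappa$ so that the right side is at most $\frac12$. By continuity $Y(T)\le\frac12$. Hence Lemma 5.1 applies to every $W_\rho$ on $[0,T]$.

For $r\ge\frac12$, (5.1) for $W_{2r}$ gives
$$\int_{B_r}w(x,-\sigma)\,dx\le C_1\kappa r^{n+p/(p-2)},$$
with $C_1$ independent of $\sigma$. The right side of (5.4) equals $\kappa\sigma^{-1/(p-2)}r^{n+p/(p-2)}$. Fix $\sigma$ with $\sigma^{-1/(p-2)}\ge C_1$. This proves (5.4) for $r\ge\frac12$.

For $r\le\frac12$, (5.2) for $W_1$ bounds the left side of (5.4) by $\kappa'+CT^{-1}k^{-\varepsilon_0}$. Finally choose $k$ large and $\kappa'$ small. ∎

**Proof that $J_{\mathcal A}\ge c_0\lambda_*$.** Suppose $\sum\delta_j(\lambda)<\infty$. Let $h=c_0\lambda$, where the constant $c_0\in(0,1)$ is chosen below.

*Step 1: capacity bounds.* With $\sigma=2^{-N}$ from Lemma 5.2, put
$$t_i=-\sigma^i,\qquad A=\sigma^{-1/|p-2|},\qquad e_i=i^{-2}+A\sum_{j=Ni+1}^{Ni+N}\delta_j(\lambda).$$
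Then $\sum e_i<\infty$, and $[t_i,t_{i+1}]$ is the union of the corresponding $N$ intervals $I_j$.

Let $\delta\ge e_i$ and $r^p=\delta^{p-2}\sigma^i$. For each of these $j$ we have $r=r_j(\delta')$ with $\delta/A\le\delta'\le A\delta$. In particular $\delta'>\delta_j(\lambda)$, so $\delta'$ is not admissible. By (C1) and (C2),
$$\operatorname{cap}_h\big(E\cap(\overline B_r\times[t_i,t_{i+1}])\big)\le Cc_0^\vartheta\,\delta r^n.\tag{5.5}$$

*Step 2: potentials.* Fix $\varepsilon\in(0,h)$ and a large $i_0$. Take $R\ge1$ with $R^p\ge h^{p-2}$ and $\overline\Theta\subset B_R\times(-R,R)$. Put
$$K=E\cap(\overline B_R\times[t_{i_0+1},R]),\qquad f(x,t)=h\min\{1,(1-t/t_{i_0+1})_+\}.$$
Let $u_\ell$ be the potential of $h(1-\ell\operatorname{dist}(\cdot,K))_+$ in $B_{5R}\times(-5R,5R)$. For large $\ell$ we have $u_\ell=h$ on $K$, $u_\ell(\cdot,t_{i_0})=0$, and $\overline Hf\le u_\ell$.

The measure $\mu_\ell$ of $u_\ell$ is carried by the closed $1/\ell$-neighbourhood of $K$. So Lemma 2.1, (C2) and (5.5) give
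$$\limsup_{\ell\to\infty}\mu_\ell(B_r\times[t_i,t_{i+1}])\le Cc_0^\vartheta\,\delta r^n$$
for each $i,\delta,r$ as in Step 1.

For fixed $i$, finitely many $\delta$ suffice to verify smallness. If $p<2$, only $\delta=e_i$ is needed, because as $\delta$ increases the ball shrinks and $\delta r^n$ increases. If $p>2$, use $\delta=e_i,2e_i,4e_i,\dots$ until $r\ge3R$; this costs a factor $2^\omega$.

We can therefore fix $c_0=c_0(n,p,\Lambda)$ with the following property. For any $i_1>i_0$ and all sufficiently large $\ell$, the measure $\mu_\ell(\,\cdot\times(t_i,t_{i+1}))$ is $(\kappa',\sigma^i,e_i)$-small for $i_0\le i<i_1$.

*Step 3: iteration.* Define
$$d_{i_0}=l_{i_0}=e_{i_0},\qquad d_{i+1}=\tfrac12d_i+e_{i+1},\qquad l_{i+1}=l_i+kd_i.$$
Then $d_i\ge e_i$ and $\sum_{i\ge i_0}d_i\le2\sum_{i\ge i_0}e_i$. By Lemma 5.2 and induction, $(u_\ell(\cdot,t_i)-l_i)_+$ is $(\kappa,\sigma^i,d_i)$-small for $i_0\le i\le i_1$.

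Hence there is a point $z=(x,t_{i_1})$ with $|x|^p<d_{i_1}^{p-2}\sigma^{i_1}$ and
$$u_\ell(z)\le l_{i_1}+Cd_{i_1}\le C\sum_{i\ge i_0}e_i<\varepsilon,$$
provided $i_0$ was chosen large enough. Since $i^{-2}\le d_i$ and the $d_i$ are bounded, these points tend to the origin as $i_1\to\infty$. They eventually lie in $\Theta$, because $u_\ell=h$ on $K$. At these points $\overline Hf<\varepsilon$, whereas $f(0)=h$. So $J_{\mathcal A}\ge h-\varepsilon$. Letting $\varepsilon\to0$ gives $J_{\mathcal A}\ge c_0\lambda$. ∎

**End of the proof of Theorem A.** The two bounds give statements 1 and 2.

Let $p<2$ and $L\ge1$. If $\delta$ is $(j,L\lambda)$-admissible, put $\delta'=L^{-1/(\vartheta\omega)}\delta$. Then $r_j(\delta')\ge r_j(\delta)$, and (C1) shows that $\delta'$ is $(j,\lambda)$-admissible. Thus
$$\delta_j(\lambda)\le\delta_j(L\lambda)\le L^{1/(\vartheta\omega)}\delta_j(\lambda).$$
So convergence of the series does not depend on $\lambda$, and $\lambda_*\in\{0,\infty\}$. This is statement 3. ∎

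## 6. Proof of Theorem B

Constants may now depend on $\alpha$. For $p<2$ put $a_j=(\tau_j/\zeta_j^p)^{1/(2-p)}\in(0,\infty]$.

**Regularity.** Let $0<q\le\lambda$, and suppose $r=r_j(q)$ satisfies $\zeta_j\le r\le1$. At some time $s\in I_j$ we have $|E_s\cap B_{2r}|\ge2^{-n}\alpha|B_{2r}|$. The number $M$ defined by $bM^{2-p}(2r)^p=|s|$ is comparable to $q$. So (F4) shows that $q$ is $(j,C\lambda)$-effective, with $L=32n$.

If $p<2$, take $q_j=\min\{\lambda,a_j\}$. Replace by zero the terms with $r_j(q_j)>1$, which have a finite sum. If $p>2$, take $q_j=\lambda$ for the infinitely many $j$ with $\zeta_j\le r_j(\lambda)\le1$, and $q_j=0$ otherwise. In both cases Proposition 4.1 gives $J\le C\lambda$ for every $\lambda>0$.

**Irregularity for $p>2$.** Suppose $\zeta_j^p\ge\varepsilon\tau_j$ for large $j$. For small $\lambda$, (2.4) forces every admissible $\delta$ to satisfy $\delta^{p-2}<\varepsilon$. But then $E\cap(\overline B_r\times I_j)$ is empty. So $\delta_j(\lambda)=0$ for large $j$, and Theorem A applies.

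**Irregularity for $p<2$.** Let $g(y)=D(1-|y|^{p'})^{-p/(2-p)}$ in $B_1$. Then
$$|\nabla g|^{p-2}\nabla g=c(p)D^{p-1}(1-|y|^{p'})^{1-p/(2-p)}\,y.$$
Hence $\Delta_pg\le CD^{p-2}g\le g/(2-p)$ for large $D$. It follows that
$$V(x,t)=\big((t+2\tau_j)/\rho^p\big)^{1/(2-p)}g(x/\rho)$$
is a supersolution in $B_\rho\times(-2\tau_j,\infty)$ with infinite lateral values.

Choose $j_0$ with $\sum_{j\ge j_0}a_j$ small. Define
$$\rho_{j_0}=\zeta_{j_0}/2,\qquad\rho_{j+1}=\min\{2^{-1/(2p)}\rho_j,\ \zeta_{j+1}/2\},\qquad b_j=(\tau_j/\rho_j^p)^{1/(2-p)}.$$
Then $\overline B_{\rho_j}\times I_j\subset\Theta$ and $b_{j+1}\le2^{-1/(4-2p)}b_j+Ca_{j+1}$. So $\sum_{j\ge j_0}b_j\le C\sum_{j\ge j_0}a_j$.

Let $f=\min\{1,(1+t/\tau_{j_0})_+\}$ and $u=\overline Hf$, which is a solution by [12, Theorem 5.1]. Since $f$ is itself a supersolution, $u\le0$ at time $-2\tau_{j_0}$.

If $u\le l$ on $\overline B_{\rho_j}\times\{-2\tau_j\}$, comparison with $l+V$ gives $u\le l+Cb_j$ on $\overline B_{\rho_{j+1}}\times\{-\tau_j\}$. By induction, $u(0,-\tau_j)\le C\sum_{i\ge j_0}a_i\le\frac12$ for all $j\ge j_0$. As $f(0)=1$, the origin is irregular. ∎

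## 7. Examples

### Proof of Theorem C

Let $s_k=4^{-k}$ and $\varrho_k^p=2^{-k}s_k$, and put
$$\Theta=(B_1\times(-1,0))\setminus\bigcup_{k\ge1}P_k,\qquad P_k=\overline B_{\varrho_k}\times\{-s_k\}.$$
Taking $F=0$ and thin time cutoffs gives $\operatorname{cap}_\lambda(P_k)\le C\lambda\varrho_k^n$. By (2.4), admissible radii are less than $1$ for large $j$. So, for large $j$, either $\delta_j(\lambda)=0$, or $-s_k\in I_j$ for one $k$ and $\delta_j(\lambda)^\omega\le C\lambda2^{-kn/p}$. The series converges, and the origin is irregular.

For a suitable $c=c(n,p)>0$, the functions
$$S_k(x,t)=c\,\big(|x|^p/(s_k-t)\big)^{1/(p-2)}$$
solve $u_t=\Delta_pu$ for $t<s_k$ (a direct computation, as in [5]). At $t=-s_k$ and $|x|>\varrho_k$,
$$S_k-S_{k-1}>h_k:=c\,\big(2^{-1/(p-2)}-5^{-1/(p-2)}\big)2^{-k/(p-2)}.$$
Put $H_k=\sum_{i>k}h_i$ and define, in $\Theta$,
$$w(x,t)=\min\{H_k+S_k(x,t):k\ge0,\ t>-s_k\}.$$
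Near a point of $\Theta$ with $t=-s_k$, the $k$th function is larger than the $(k-1)$th. So $w$ is locally the minimum of finitely many solutions, and hence is superparabolic.

We have $\limsup_{z\to0}w\le H_k$ for every $k$, so $w\to0$ at the origin. Near a boundary point with $t<0$, $w$ is bounded below by some $H_k>0$. Near $(x,0)$ with $x\ne0$, the bound $w\ge S_0$ gives a positive lower limit. Thus $w$ is a barrier. ∎

### The range in Theorem A is optimal

Let $n\ge2$, and consider $u_t=\Delta_pu$.

**The case $1<p<p_c$.** Let $X$ be the union of $\{0\}$ and the closed balls with centres $(2^{-k},0,\dots,0)$ and radii $2^{-k-2}k^{-1/n}$, $k\ge1$. Put $\Theta=(B_1\setminus X)\times(-1,1)$.

The elliptic Wiener series of $X$ at $0$ is comparable to $\sum k^{-(n-p)/(n(p-1))}$, which converges. So the origin is irregular, by [13] and [6, Theorem 3.9].

However, $|X\cap B_r|\ge cr^n/\log(1/r)$ for small $r$. By (C4), $\delta_j(\lambda)\ge c\lambda/j$ for large $j$. So our series diverges for every $\lambda$.

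**The case $p=p_c$.** The origin is regular for $\Theta=\{0<-t<|x|^p<1\}$, by [2, Theorem 1.1]. Here $\delta r_j(\delta)^n=\tau_j^{n/p}$ for all $\delta$. For $r<1$ and $\lambda\le1$, (C3) gives
$$\operatorname{cap}_\lambda(E\cap(\overline B_r\times I_j))\le C\lambda^\vartheta\tau_j^{n/p}.$$
So for small $\lambda$ only radii $r\ge1$ can be admissible. Then $\delta_j(\lambda)\le\tau_j^{1/(2-p)}$, and our series converges.

These examples concern the criterion. They do not decide whether independence of the operator, the analogue of [16], persists for $p\le p_c$.

## References

1. B. Avelin, M. Parviainen, *Wiener's criterion and resolutivity for the $p$-parabolic equation*, arXiv:2610.26466.
2. B. Avelin, M. Parviainen, *Regularity of soda-can domains for the $p$-parabolic equation*, arXiv:2610.06497.
3. P. Bénilan, M. G. Crandall, M. Pierre, *Solutions of the porous medium equation in $\mathbb R^N$ under optimal conditions on initial values*, Indiana Univ. Math. J. 33 (1984).
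4. L. Boccardo, T. Gallouët, *Non-linear elliptic and parabolic equations involving measure data*, J. Funct. Anal. 87 (1989).
5. A. Björn, J. Björn, U. Gianazza, *The Petrovskiĭ criterion and barriers for degenerate and singular $p$-parabolic equations*, Math. Ann. 368 (2017); arXiv:1509.02279.
6. A. Björn, J. Björn, U. Gianazza, M. Parviainen, *Boundary regularity for degenerate and singular parabolic equations*, Calc. Var. PDE 52 (2015); arXiv:1310.6845.
7. E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.
8. E. DiBenedetto, U. Gianazza, V. Vespri, *Harnack's Inequality for Degenerate and Singular Parabolic Equations*, Springer, 2012.
9. E. DiBenedetto, M. A. Herrero, *On the Cauchy problem and initial traces for a degenerate parabolic equation*, Trans. Amer. Math. Soc. 314 (1989).
10. J. Droniou, A. Porretta, A. Prignet, *Parabolic capacity and soft measures for nonlinear equations*, Potential Anal. 19 (2003).
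11. U. Gianazza, N. Liao, T. Lukkari, *A boundary estimate for singular parabolic diffusion equations*, NoDEA 25 (2018).
12. T. Kilpeläinen, P. Lindqvist, *On the Dirichlet boundary value problem for a degenerate parabolic equation*, SIAM J. Math. Anal. 27 (1996).
13. T. Kilpeläinen, J. Malý, *The Wiener test and potential estimates for quasilinear elliptic equations*, Acta Math. 172 (1994).
14. R. Korte, T. Kuusi, J. Siljander, *Obstacle problem for nonlinear parabolic equations*, J. Differential Equations 246 (2009).
15. R. Korte, T. Kuusi, M. Parviainen, *A connection between a general class of superparabolic functions and supersolutions*, J. Evol. Equ. 10 (2010).
16. W. Littman, G. Stampacchia, H. F. Weinberger, *Regular points for elliptic equations with discontinuous coefficients*, Ann. Scuola Norm. Sup. Pisa 17 (1963).
17. M. Pierre, *Parabolic capacity and Sobolev spaces*, SIAM J. Math. Anal. 14 (1983).
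18. I. I. Skrypnik, *A necessary condition for the regularity of a boundary point for degenerating parabolic equations with measurable coefficients*, Ukrainian Math. J. 56 (2004).
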